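\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amssymb,amsmath,amsthm,enumerate,hyperref}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbf P}
\newcommand{\EE}{\mathbf E}
\newcommand{\Om}{\Omega}
\newcommand{\Gam}{\Gamma}
\newcommand{\gam}{\gamma}
\newcommand{\Lam}{\Lambda}
\newcommand{\om}{\omega}
\newcommand{\ep}{\epsilon}
\newcommand{\bd}{\partial}
\newcommand{\tX}{\widetilde X}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\renewcommand{\phi}{\varphi}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Li}{Li}
\DeclareMathOperator{\Lip}{Lip}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
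\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theorem*}{Theorem}

\title{Exponential mixing for the geodesic flow of rank one Hilbert geometries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the geodesic flow of a closed rank one convex projective manifold, of any dimension, is exponentially mixing of all orders for its measure of maximal entropy. Strict convexity is not assumed, so the result applies to the Benoist 3-manifolds. We deduce that balls of radius $\rho$ mix in time $O(\log 1/\rho)$, which is the optimal order, and we count closed geodesics with a power saving. The exponential mixing and counting theorems also hold for convex cocompact quotients.
\end{abstract}

\maketitle

\section{Introduction}

We study the speed of mixing of the geodesic flow $\phi^t$ of a closed manifold $M=\Om/\Gam$, where $\Om\subset\R\mathbb P^d$ is a properly convex domain with its Hilbert metric and $d\ge2$. If $\Om$ is strictly convex, the flow is Anosov \cite{Ben1}. Otherwise it is neither $C^1$ nor uniformly hyperbolic. The basic examples are the Benoist 3-manifolds \cite{Ben4}, which contain flat tori.

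Bray proved that the flow of a Benoist 3-manifold is topologically mixing \cite{Br1} and carries an ergodic measure of maximal entropy \cite{Br2}. Blayac \cite{Bl1,Bl2,Bl3} extended this to all closed manifolds of \emph{rank one} in the sense of Islam \cite{Is}, and showed that the measure of maximal entropy $m$ is unique, mixing and fully supported. By Zimmer's theorem \cite{Zi}, $M$ has rank one unless $\Om$ is decomposable or symmetric of higher rank. These results give no rate of mixing. Our main theorem gives an exponential rate in the same generality.

\begin{theorem*}[Theorem \ref{thm:mix}]
Let $M$ be a closed rank one convex projective manifold. For every $\alpha\in(0,1]$ there is $c>0$ such that, for all $\alpha$-H\"older functions $f_0,\dots,f_k$ on $SM$ and all $t_0<\dots<t_k$,
\[
\Big|\int\prod_{i=0}^k f_i\circ\phi^{t_i}\,dm-\prod_{i=0}^k\int f_i\,dm\Big|\le C_{\alpha,k}\,e^{-c\min_i(t_{i+1}-t_i)}\prod_{i=0}^k\|f_i\|_\alpha .
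\]
\end{theorem*}

We also obtain a sharp quantitative form of topological mixing. It holds for all balls, including those centered on flats.

\begin{theorem*}[Theorem \ref{thm:top}]
For such $M$ there is $C>0$ such that any two balls $U,U'\subset SM$ of radius $\rho\le1/2$ satisfy $\phi^tU\cap U'\ne\varnothing$ for all $t\ge C\log(1/\rho)$. The order $\log(1/\rho)$ is optimal.
\end{theorem*}

Let $\delta$ be the critical exponent of $\Gam$, and let $\pi(t)$ count the oriented primitive rank one closed geodesics of length at most $t$. Blayac and Zhu \cite{BZ} proved that $\pi(t)\sim e^{\delta t}/\delta t$. We add an error term.

\begin{theorem*}[Theorem \ref{thm:count}]
For such $M$ there is $c>0$ with $\pi(t)=\Li(e^{\delta t})+O(e^{(\delta-c)t})$.
\end{theorem*}

The first and third theorems are proved for all non-elementary rank one convex cocompact quotients, which is the setting of Blayac's uniqueness theorem. For closed strictly convex manifolds, exponential mixing and counting with an error term are due to Delarue, Monclair and Sanders \cite{DMS}; see also Chow and Sarkar \cite{CS}. Those works use uniform hyperbolicity. The paper \cite{DMS} treats all H\"older equilibrium states, while we treat only $m$. Our exponents are not explicit.

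The paper is organized as follows. In Section \ref{sec:back} we lift the flow to a space of flags on which it is linear, a device also used in \cite{DMS}. In Section \ref{sec:aut} we find a cross section whose return elements are uniform contractions. In Section \ref{sec:rec} we prove a large deviation bound for returns, by an insertion argument like that of Yang \cite{Ya}. We then write a bump function as a positive combination of its own translates, which replaces a Markov partition. Greedy decompositions of this kind go back to Connell and Muchnik \cite{CM}; see also the appendix of \cite{LNP}. Section \ref{sec:sym} proves a Dolgopyat estimate \cite{Do} for the resulting countable shift. It uses a metric defined by the sizes of cylinders, as in Stoyanov \cite{St}, and discards bad scales by large deviations, as in \cite{TZ,LPS}. Section \ref{sec:mix} deduces mixing by the Laplace transform method (cf.\ \cite{AGY}), and Section \ref{sec:count} counts closed geodesics by a version of Margulis' argument \cite{Ma}.

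\section{Background}\label{sec:back}

The letters $C,c$ denote positive constants which may change from line to line, and $A\asymp B$ means $cA\le B\le CA$.

Let $V=\R^{d+1}$, and let $\cC\subset V$ be an open convex cone over $\Om$. For $q\in\overline\cC$ and $q'\in\cC$ put $[q:q']=\inf\{\lambda:\lambda q'-q\in\cC\}$. This is the maximum of $f(q)/f(q')$ over nonzero linear forms $f\ge0$ on $\cC$. The Hilbert metric is $d_\Om(q,q')=\frac12\log([q:q'][q':q])$, and the geodesic flow moves along projective lines at unit speed. We fix $o\in\Om$ and a Riemannian metric on the sphere bundle $SM$. The group $\Gam$ is discrete and torsion-free, and we represent its elements by matrices of determinant $\pm1$ preserving $\cC$. The translation length $\ell(\gam)$ is half the logarithm of the ratio of the largest and smallest moduli of eigenvalues of $\gam$.

\subsection{Rank one manifolds}

A point $\xi\in\bd\Om$ is \emph{smooth} if it has a unique supporting hyperplane. It is \emph{regular} if moreover it lies on no nontrivial closed segment in $\bd\Om$. If $q_n\in\Om$ converges to a regular point and $d_\Om(q_n,q_n')$ is bounded, then $q_n'$ has the same limit. A line has \emph{rank one} if both its endpoints are regular. A nontrivial element of $\Gam$ has rank one if it translates such a line, and $M$ has rank one if such an element exists.

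Throughout, we assume that $M$ has rank one, that $\Gam$ is not virtually cyclic, and that $\Gam$ is \emph{convex cocompact}. The last condition means that the convex hull in $\Om$ of the accumulation points of all orbits has nonempty compact quotient, called the convex core. Closed rank one manifolds satisfy these assumptions. For smooth $\xi$ let $b_\xi(q,q')=\lim_{z\to\xi}(d_\Om(q,z)-d_\Om(q',z))$.

\begin{theorem}[{\cite[Theorems 1.3, 1.6, Propositions 1.5, 1.7]{Bl2}, \cite{Bl3}}]\label{thm:blayac}
Let $\delta$ be the exponential growth rate of $\#\{\gam:d_\Om(o,\gam o)\le t\}$.
\begin{enumerate}[(a)]
\item There are finite nonatomic measures $(\nu_q)_{q\in\Om}$ on $\bd\Om$, carried by regular points, with $\gam_*\nu_q=\nu_{\gam q}$ and $d\nu_q/d\nu_{q'}(\xi)=e^{-\delta b_\xi(q,q')}$. Their support is the closure of the set of attracting points of proximal elements of $\Gam$.
\item The measure $e^{\delta(b_\eta(o,q)+b_\xi(o,q))}d\nu_o(\eta)\,d\nu_o(\xi)\,dt$ on $S\Om$, where $q$ is any point of the line $(\eta\xi)$, descends to a finite, compactly supported, ergodic measure $m$ on $SM$. Once normalized, $m$ is the unique measure of maximal entropy on the set of orbits contained in the convex core.
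\item For some $\delta'\in(0,\delta)$, there are $O(e^{\delta't})$ conjugacy classes with $\ell\le t$ that do not have rank one.
\item If $M$ is closed, the support of $\nu_o$ is $\bd\Om$.
\end{enumerate}
\end{theorem}

We scale the $\nu_q$ so that $m$ is a probability measure.

\subsection{Flags}

The group $\Gam$ acts on $W=\End(V)$ by conjugation and preserves the form $\ip z{z'}=\operatorname{tr}(zz')$. We write $\gam z$ for this action and fix Euclidean norms on $V$ and $W$. A \emph{flag} is a matrix $x=\xi\otimes\xi^*$, where $\xi\in\bd\cC\smallsetminus\{0\}$ and $\xi^*$ is a nonzero form with $\xi^*\ge0$ on $\cC$ and $\xi^*(\xi)=0$. Flags up to positive scalars form a compact space. It projects onto $\bd\Om$, with a single point over each smooth point. We have $\ip{\eta\otimes\eta^*}{\xi\otimes\xi^*}=\eta^*(\xi)\xi^*(\eta)\ge0$. In particular $\ip xx=0$, and a flag over a regular point, which we call regular, pairs positively with every flag not proportional to it.

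Put $|x|_q=\xi^*(q)[\xi:q]$, so that $|\gam x|_{\gam q}=|x|_q$ and $|x|_o\asymp|x|$. When $z$ tends to a smooth point $\xi$, the forms realizing $[q:z]$ tend projectively to $\xi^*$. Hence $[q:z]/[q':z]\to\xi^*(q)/\xi^*(q')$, and
\begin{equation}\label{eq:bus}
b_\xi(q,q')=\tfrac12\log(|x|_q/|x|_{q'}).
\end{equation}
Since $\gam$ preserves $\cC$, we have $\|\gam\|_V\asymp|\gam o|\asymp[\gam o:o]$. Therefore
\begin{equation}\label{eq:norm}
\|\gam^{\pm1}\|_W\asymp\|\gam\|_V\|\gam^{-1}\|_V\asymp e^{2d_\Om(o,\gam o)}.
\end{equation}

The measures $\nu_q$ lift uniquely to flags modulo scalars. Let $\Lam$ be their support there. It has no isolated points, and regular flags are dense in it. Let $\tX$ be the set of pairs $(y,x)$ of flags representing points of $\Lam$ such that $\ip yx=1$ and the base points of $y$ and $x$ span a line meeting $\Om$. Set
\[
\phi^t(y,x)=(e^{-2t}y,e^{2t}x).
\]
We can write $y=\eta\otimes\eta^*$ and $x=\xi\otimes\xi^*$ with $\eta^*(\xi)=\xi^*(\eta)=1$, and send $(y,x)$ to the unit vector at $[\eta+\xi]$ pointing to $[\xi]$. This map $\tX\to S\Om$ is proper and locally Lipschitz, and it commutes with $\Gam$ and with the flow. Its image is the lift of the support of $m$, and it is injective over rank one lines.

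Thus $X=\tX/\Gam$ is compact, and $m$ lifts to a fully supported ergodic measure on $X$, still denoted $m$. We write $\widetilde m$ for the corresponding measure on $\tX$. Fix a metric on $X$ that is locally bi-Lipschitz to the Euclidean metric of $W\times W$. Then $\phi^t$ is $Ce^{C|t|}$-Lipschitz. It suffices to prove exponential mixing on $X$.

\subsection{Coordinates}\label{sec:coord}

Given $(e^-,e^+)\in\tX$, normalize flags $x$ near $e^+$ by $\ip x{e^-}=1$, and flags $y$ near $e^-$ by $\ip y{e^+}=1$. We write $\gam\cdot x$ and $\gam\cdot y$ for normalized images. Let $D^\pm$ be closed balls of $\Lam$ about $e^\pm$, so small that all pairs in $D^-\times D^+$ span lines meeting $\Om$ and satisfy $\frac12\le\ip yx\le2$. Put
\[
[y,x,u]=\big(e^{-2u}y/\ip yx,\ e^{2u}x\big)\in\tX,\qquad \sigma(\gam,x)=\tfrac12\log\ip{\gam x}{e^-}.
\]
The flow translates $u$, and $\gam[y,x,u]=[\gam\cdot y,\gam\cdot x,u+\sigma(\gam,x)]$. By \eqref{eq:bus}, the measures $d\nu^\pm=|\cdot|_q^{\delta/2}d\nu_q$ on normalized flags do not depend on $q$. Also $|x|_q=|y|_q=1$ when $q$ is the footpoint of $(y,x)\in\tX$. It follows that
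\begin{equation}\label{eq:conf}
d\nu^+(\gam\cdot x)=e^{-\delta\sigma(\gam,x)}d\nu^+(x),\qquad d\widetilde m=\ip yx^{-\delta/2}d\nu^-(y)\,d\nu^+(x)\,du.
\end{equation}

\section{Properties of automorphisms}\label{sec:aut}

\begin{lemma}\label{lem:limit}
Suppose that $v_n\to v$ and $\gam_n^{-1}\phi^{t_n}v_n\to v'$ in $\tX$, with $t_n\to\infty$. Suppose that the forward flag $x=\xi\otimes\xi^*$ of $v$ and the backward flag $y=\eta\otimes\eta^*$ of $v'$ are regular. Then, up to positive scalars, $\gam_n\to\xi\otimes\eta^*$ and $\gam_n^{-1}\to\eta\otimes\xi^*$ in $\End(V)$. There are $\lambda_n\to\infty$ such that, in $\End(W)$,
\[
\gam_n/\lambda_n\to\ip\cdot y\,x,\qquad \gam_n^{-1}/\lambda_n\to\ip\cdot x\,y.
\]
Such a sequence $\gam_n$ exists for any two regular flags $x,y\in\Lam$.
\end{lemma}

\begin{proof}
Let $G$ and $G'$ be limits of $\gam_n/\|\gam_n\|_V$ and $\gam_n^{-1}/\|\gam_n^{-1}\|_V$ along a common subsequence. They preserve $\overline\cC$, so they do not vanish at any point of $\cC$. The footpoint of $\phi^{t_n}v_n$ tends to $[\xi]$. Hence $Gq\in\R_+\xi$, where $q$ is the footpoint of $v'$. For small $z\in V$ we have $Gq\pm Gz\in\overline\cC$, and $\xi$ is extremal, so $Gz\in\R\xi$. Thus $G=\xi\otimes f$ with $f\ge0$ on $\cC$. In the same way $G'=\eta\otimes f'$.

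By \eqref{eq:norm}, $GG'=G'G=0$, that is, $f(\eta)=f'(\xi)=0$. Smoothness forces $f\in\R_+\eta^*$ and $f'\in\R_+\xi^*$. The limit of $\gam_n$ on $W$ is a multiple of $z\mapsto GzG'$, hence of $\ip\cdot y\,x$. The operator $\gam_n^{-1}$ is the adjoint of $\gam_n$.

For the last claim, choose $v$ and $v'$ with the given flags and use that $m$ is ergodic and fully supported.
\end{proof}

\begin{corollary}\label{cor:span}
The action of $\Gam$ on $\Lam$ is minimal. Every nonempty open subset of $\Lam$ spans the subspace $E=\operatorname{span}\Lam$ of $W$.
\end{corollary}

\begin{proof}
Given finitely many points of $\Lam$ and a nonempty open set $O$, apply Lemma \ref{lem:limit} with $x\in O$ and with $y$ different from these points. Then some $\gam_n$ moves all of them into $O$. Apply this to a single point, and to a basis of $E$.
\end{proof}

From now on we use coordinates centered at a pair $(e^-,e^+)$ of regular flags whose orbit in $X$ is not periodic. Almost every point has these properties. Put $\tau(\gam)=\sigma(\gam,e^+)$. We call $\gam$ a \emph{contraction} if
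\begin{itemize}
\item $\tau(\gam)\ge10$ and $\|\wedge^2\gam\|_W\le e^{4\tau(\gam)}/40$;
\item $\gam\cdot D^+\subset D^+$ and $\gam^{-1}\cdot D^-\subset D^-$, and both maps are $\frac1{10}$-Lipschitz.
\end{itemize}
If $w$ is a product of contractions, then $y_w=w^{-1}\cdot e^-$ lies in $D^-$, and
\begin{equation}\label{eq:sigma}
\sigma(w,x)=\tau(w)+\tfrac12\log\ip x{y_w}\qquad(x\in D^+).
\end{equation}
So $|\sigma(w,x)-\tau(w)|\le\frac12\log2$ and $|\tau(ww')-\tau(w)-\tau(w')|\le\frac12\log2$. Since $w[y_w,e^+,0]=[e^-,w\cdot e^+,\tau(w)]$, we have $d_\Om(o,wo)=\tau(w)+O(1)$. For a product of $k$ contractions this gives
\begin{equation}\label{eq:gap}
\|w^{\pm1}\|_W\asymp e^{2\tau(w)},\qquad\|\wedge^2w\|_W\le10^{-k}e^{4\tau(w)}.
\end{equation}

\begin{lemma}\label{lem:section}
There is $\rho_0>0$ such that the closed $\rho_0$-balls $B^\pm\subset D^\pm$ about $e^\pm$ and the set $\cS=[B^-,B^+,0]$ have the following property. If $\gam\ne1$, $t\ge0$ and $\phi^t\cS\cap\gam\cS\ne\varnothing$, then $\gam$ is a contraction.
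\end{lemma}

\begin{proof}
Otherwise there are $\gam_n\ne1$, which are not contractions, and $t_n\ge0$ such that $v_n$ and $\gam_n^{-1}\phi^{t_n}v_n$ both tend to $v_0=(e^-,e^+)$. If a subsequence of $t_n$ is bounded, then $\phi^tv_0=\gam v_0$ for some $t$ and some $\gam\ne1$. This is impossible, since $\Gam$ acts freely and $v_0$ is not periodic. So $t_n\to\infty$. By Lemma \ref{lem:limit}, $\tau(\gam_n)\to\infty$, and $e^{-2\tau(\gam_n)}\gam_n^{\pm1}\to\ip\cdot{e^\mp}e^\pm$. Hence $\gam_n$ is a contraction for large $n$.
\end{proof}

An orbit in $\tX$ \emph{crosses} $\gam$ when it passes through a point $\gam[y,x,0]\in\gam\cS$. The crossing is \emph{deep} if $|x-e^+|\le\rho_0/2$. An orbit crosses each element at most once. If it crosses $\gam$ and then $\gam'$, then $\gam^{-1}\gam'$ is a contraction, and the two times differ by at least $9$.

\section{Recurrence behavior}\label{sec:rec}

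\subsection{Large deviations}

Let $\mu$ be either $\nu_o$ or, when $M$ is closed, the surface measure of $\bd\Om$ viewed in the unit sphere of $V$. Both measures are carried by smooth points, so we regard them as measures on $\Lam$. The Jacobian of $\gam$ for $\mu$ at $\xi\otimes\xi^*$ is comparable to
\[
(|\gam\xi|/|\xi|)^{-p}\,(|\xi^*\gam^{-1}|/|\xi^*|)^{-p'}.
\]
For $\nu_o$ this holds with $p=p'=\delta/2$, by \eqref{eq:bus}. For surface measure it holds with $(p,p')=(d,-1)$. Indeed, for unit $\xi$ and $\xi^*$, the Jacobian on the sphere is $|\gam\xi|^{-d-1}$, and distances to the tangent hyperplane are multiplied by $|\gam\xi|^{-1}|\xi^*\gam^{-1}|^{-1}$.

Put $J(\gam)=\|\gam\|_V^{-p}\|\gam^{-1}\|_V^{-p'}$. For $\mu=\nu_o$ we have $J(\gam)\asymp e^{-\delta d_\Om(o,\gam o)}$. Two facts follow from \eqref{eq:norm}.
\begin{enumerate}[(J1)]
\item If $|\gam x|\ge c\|\gam\|_W|x|$, the Jacobian of $\gam$ at $x$ is comparable to $J(\gam)$.
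\item If $d_\Om(o,go)+d_\Om(go,\gam o)\le d_\Om(o,\gam o)+C$, then $J(\gam)\asymp J(g)J(g^{-1}\gam)$.
\end{enumerate}
In each case we have one upper bound for the action on $V$ and one for the action on $V^*$. Their product is sharp up to a constant, so each of them is.

\begin{proposition}\label{prop:ld}
Let $Z\subset\tX$ be compact. For $\kappa>0$, let $\cB_t$ be the set of $\gam$ for which some $v\in Z$ with $\phi^tv\in\gam Z$ has at most $\kappa t$ deep crossings during $[0,t]$. If $\kappa$ is small, then $\sum_{\gam\in\cB_t}J(\gam)\le Ce^{-ct}$, and
\begin{equation}\label{eq:ld}
\mu\{x\in B^+:[e^-,x,0]\text{ has at most $\kappa t$ deep crossings during }[0,t]\}\le Ce^{-ct}.
\end{equation}
\end{proposition}

\begin{proof}
We may assume that $\cS\subset Z$ and $\Gam Z=\tX$. Let $\cV_n$ be the set of $g$ for which some $v\in Z$ with $\phi^nv\in gZ$ has no deep crossing during $[0,n]$. Put $a_n=\sum_{g\in\cV_n}J(g)$. We first show that $\sum_na_n<\infty$.

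Take distinct regular points $\xi_1,\xi_2$ in the support of $\nu_o$, and closed sets $Y_i\not\ni\xi_i$ with $Y_1\cup Y_2=\overline\Om$. By compactness there are $R>0$ and neighborhoods $N_i$ of $\xi_i$ in $\bd\Om$ such that every segment from $Y_i$ to $N_i$ meets the Hilbert ball $B(o,R)$. Enlarge $R$ so that this ball contains the footpoints of $Z$.

The base points of $e^-$ and $e^+$ are regular. So they have open neighborhoods $O^-$ and $O^+$ in $\overline\Om$ with the following property: an orbit segment of $\tX$ that starts within Hilbert distance $2R$ of $O^-$ and ends within distance $2R$ of $O^+$ has a deep crossing. Let $O\subset\bd\Om$ be a small neighborhood of the base point of $e^+$, with closure in $O^+$. Lemma \ref{lem:limit}, applied with $y=e^-$ and $x$ over $\xi_i$, gives $h_i\in\Gam$ with $h_i^{-1}Y_i\subset O^-$ and $h_iO\subset N_i$.

For $g\in\cV_n$ choose $i$ with $g^{-1}o\in Y_i$, and put $H_g=gh_iO$. The ray from $o$ to any $\xi\in H_g$ meets $B(go,R)$. For smooth $\xi$ this gives $b_{g^{-1}\xi}(g^{-1}o,o)\ge d_\Om(o,go)-2R$. So $\mu(H_g)\asymp J(g)$, by \eqref{eq:bus} and (J1).

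Suppose that $\xi\in H_g\cap H_{g'}$ with $g\in\cV_n$ and $g'\in\cV_{n'}$. Let $q'$ be a point of the ray $[o,\xi)$ within distance $R$ of $g'o$. The element $(gh_i)^{-1}$ maps this ray to a ray from $O^-$ to $O$, which passes at bounded distance from $o$ at time $n+O(1)$. The image of $q'$ is reached at time $n'+O(1)$, so it lies in $O^+$ once $n'-n$ exceeds a constant. In that case the orbit segment witnessing $g'\in\cV_{n'}$ has a deep crossing, a contradiction. So $|n-n'|$ is bounded, and then so is $d_\Om(go,g'o)$. Hence each $\xi$ lies in $H_g$ for boundedly many pairs $(n,g)$, and $\sum a_n\le C\mu(\Lam)$.

Now fix an integer $L$ with $a_L\le1$, let $t\ge L$, and put $n=\lfloor t/L\rfloor$. For $\gam\in\cB_t$ with witness $v$, choose $g_i$ with $\phi^{iL}v\in g_iZ$ and $g_0=1$. By (J2),
\[
J(\gam)\le C_LC_1^n\prod_{i=1}^nJ(g_{i-1}^{-1}g_i),
\]
where $C_1$ does not depend on $L$. The increments $g_{i-1}^{-1}g_i$ and the element $g_n^{-1}\gam$ lie in a finite set depending on $L$. Let $b_L\ge1$ bound the sum of $J$ over this set. All but at most $4\kappa Ln$ of the increments lie in $\cV_L$. If $4\kappa L\le\frac12$, summing over the positions of the exceptions gives
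\[
\sum_{\gam\in\cB_t}J(\gam)\le C_L'\big(2C_1a_L^{1/2}b_L^{4\kappa L}\big)^n.
\]
Choose $L$ with $2C_1a_L^{1/2}\le\frac14$, and then $\kappa$ with $b_L^{4\kappa L}\le2$. This proves the first bound.

Finally, if $x\in B^+$ and $[e^-,x,t]\in\gam Z$, then $|x|\asymp e^{2t}|\gam^{-1}x|\asymp\|\gam\|_W|\gam^{-1}x|$. By (J1), these $x$ form a set of measure at most $CJ(\gam)$. Summing over $\cB_t$ gives \eqref{eq:ld}.
\end{proof}

\subsection{A renewal identity}

Define $\psi(x)=1-|x-e^+|/\rho_0$ on $B^+$, and $\psi=0$ elsewhere on $\Lam$. Let $S$ be the set of elements crossed at a positive time by the orbit of some $[e^-,x,0]$ with $x\in B^+$. Each $\gam\in S$ is a contraction with $y_\gam\in B^-$. Let $\cA$ be the set of $\gam\in S$ such that $\psi>0$ on $\gam\cdot B^+$.

\begin{proposition}\label{prop:renewal}
There are $\ep_0>0$ and numbers $c_a>0$, for $a\in\cA$, such that
\[
\psi=\sum_{a\in\cA}c_a\,\psi\circ a^{-1}\quad\nu^+\text{-almost everywhere},\qquad\sum_{a\in\cA}c_ae^{-(\delta-2\ep_0)\tau(a)}<\infty.
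\]
\end{proposition}

\begin{proof}
Enumerate $S=\{\gam_1,\gam_2,\dots\}$ with $\tau$ nondecreasing. Put $R_0=\psi$ and
\[
c_j=\tfrac12\min_{\gam_j\cdot B^+}R_{j-1},\qquad R_j=R_{j-1}-c_j\,\psi\circ\gam_j^{-1}.
\]
Then $\frac12R_{j-1}\le R_j\le R_{j-1}$, and $R_j=R_{j-1}$ outside $\gam_j\cdot B^+$. In particular $c_j>0$ exactly when $\gam_j\in\cA$.

For $x\in D^+$ let $S(x)=\{\gam\in S:x\in\gam\cdot B^+\}$. The orbit of $[e^-,x,0]$ crosses each $\gam\in S(x)$, at a time within $1$ of $\tau(\gam)$. So the enumeration lists $S(x)$ in the order of crossing. If $\gam_i$ comes $k$ places before $\gam_j$ in $S(x)$, then $\gam_i^{-1}\gam_j$ is a product of $k$ contractions.

Let $x,x'\in\gam_j\cdot B^+$, and let $\gam_j$ be the $n$th element of $S(x)$. Then $\gam_j$ is a product of $n$ contractions, so $|\psi(x)-\psi(x')|\le2\cdot10^{-n}$. We have
\[
R_{j-1}(x)-R_{j-1}(x')=\psi(x)-\psi(x')+\sum_{i<j}c_i\big(\psi(\gam_i^{-1}x')-\psi(\gam_i^{-1}x)\big).
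\]
Only terms with $\gam_i\in S(x')$ can be positive. Suppose that $\gam_i$ comes $k$ places before $\gam_j$ in $S(x')$. Then the difference in parentheses is at most $2\cdot10^{-k}$, and $c_i\le\frac12R_{i-1}(x')\le2^{k-1}R_{j-1}(x')$. As $\sum_{k\ge1}5^{-k}=\frac14$, we obtain
\[
R_{j-1}(x)\le\tfrac54R_{j-1}(x')+2\cdot10^{-n}.
\]
Minimizing over $x'$ gives $c_j\ge\frac25(R_{j-1}(x)-2\cdot10^{-n})$. If the crossing of $\gam_j$ by the orbit of $[e^-,x,0]$ is deep, then $\psi(\gam_j^{-1}x)\ge\frac12$, and so
\[
R_j(x)\le\tfrac45R_{j-1}(x)+\tfrac25\,10^{-n}.
\]
By induction, the remainder at $x\in B^+$ is at most $2(4/5)^k$ after $k$ deep crossings at positive times. Together with \eqref{eq:ld} for $\nu_o$, this gives $\int R_j\,d\nu^+\le Ce^{-ct}$ for the last $j$ with $\tau(\gam_j)\le t$.

The identity follows. Moreover $\int\psi\circ a^{-1}d\nu^+\asymp e^{-\delta\tau(a)}$ by \eqref{eq:conf}. Hence $\sum_{\tau(a)>t}c_ae^{-\delta\tau(a)}\le Ce^{-ct}$, which gives the moment bound.
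\end{proof}

\section{Symbolic dynamics}\label{sec:sym}

Let $T$ be the shift on $\Sigma^+=\cA^{\mathbb N}$ and on $\Sigma=\cA^{\mathbb Z}$. A word $w$ has a length $|w|$, a cylinder $[w]\subset\Sigma^+$, and a weight $c_w$, the product of the weights of its letters. It acts through the product of its letters in $\Gam$. Distinct words may have the same product. Put
\[
x(\om)=\lim\om_1\cdots\om_n\cdot e^+,\qquad y(\om)=\lim\om_0^{-1}\om_{-1}^{-1}\cdots\om_{-n}^{-1}\cdot e^-,
\]
and $\sigma_w(\om)=\sigma(w,x(\om))$. The roof function is $r(\om)=\sigma_{\om_1}(T\om)\ge9$. We write $r_n$ for its Birkhoff sums.

\subsection{Cross-ratios}

The form $\ip\cdot\cdot$ is nondegenerate on $\overline E=E/(E\cap E^\perp)$. The vectors $e^+$ and $e^-$ are independent in $\overline E$, so $\dim\overline E\ge2$. Using the quotient norm on $\overline E$, define
\[
D(w)=e^{-4\tau(w)}\|\wedge^2w\|_{\overline E}>0,\qquad D(\varnothing)=1.
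\]

\begin{lemma}\label{lem:cross}
There are $C_0\ge1$, $\kappa_0\in(0,1]$ and a finite set $\cU$ of words of a common length $l$ such that, for every word $w$:
\begin{enumerate}[(a)]
\item For each letter $a$, we have $D(aw)\le D(w)/10$ and $e^{-C_0\tau(a)}D(w)\le D(wa)\le D(w)/10$.
\item For each word $h$ and all $\om,\om'\in[w]$, we have $|\sigma_h(\om)-\sigma_h(\om')|\le C_0D(w)$.
\item There are $u_1,\dots,u_4\in\cU$ such that
\[
|\sigma_h(\om)-\sigma_{h'}(\om)-\sigma_h(\om')+\sigma_{h'}(\om')|\ge\kappa_0D(w)
\]
whenever $\om\in[wu_1]$, $\om'\in[wu_2]$, $h$ ends with $u_3$, and $h'$ ends with $u_4$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $D(ww')\le4D(w)D(w')$ and $D(a)\le1/40$, which give the upper bounds in (a). The lower bound follows from $\|\wedge^2w\|\le\|\wedge^2(wa)\|\|a^{-1}\|^2$ and \eqref{eq:gap}.

For $\om,\om'\in[w]$ put $x=x(T^{|w|}\om)$, $x'=x(T^{|w|}\om')$, $y=y_h$ and $y'=y_{h'}$. By \eqref{eq:sigma}, the alternating sum in (c) equals
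\[
\frac12\log\frac{\ip{wx}y\ip{wx'}{y'}}{\ip{wx}{y'}\ip{wx'}y}.
\]
Each of the four pairings is comparable to $e^{2\tau(w)}$. So the absolute value of the sum is comparable to
\begin{equation}\label{eq:wedge}
e^{-4\tau(w)}\big|\ip{(\wedge^2w)(x\wedge x')}{y\wedge y'}\big|.
\end{equation}
Taking $h'=\varnothing$ proves (b).

Let $x$ and $y$ be regular flags at distance less than $\rho_0$ from $e^+$ and $e^-$, and let $\gam_n$ be given by Lemma \ref{lem:limit}. Then $\gam_n\cdot D^+\to x$, $\gam_n^{-1}\cdot D^-\to y$ and $\tau(\gam_n)\to\infty$. So $\gam_n\in\cA$ for large $n$. It follows that the closures of $\{x(\om)\}$ and $\{y(\om)\}$ have nonempty interior in $\Lam$.

By Corollary \ref{cor:span}, $E$ has bases of the form $x_i=x(\om^i)$ and $y_i=y(\tilde\om^i)$. The pairing on $\wedge^2\overline E$ is nondegenerate. So for every $w$, some choice of $x,x'$ among the $x_i$ and of $y,y'$ among the $y_i$ makes \eqref{eq:wedge} at least $cD(w)$. It stays at least $cD(w)/2$ if these four vectors move by a small amount independent of $w$. For large $l$, we may therefore take $\cU$ to consist of the words $\om^i_1\cdots\om^i_l$ and $\tilde\om^i_{1-l}\cdots\tilde\om^i_0$.
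\end{proof}

For distinct $\om,\om'\in\Sigma^+$, let $\om\wedge\om'$ be their longest common prefix, and put $\Delta(\om,\om')=D(\om\wedge\om')$. This is a metric, with $\Delta\le1$ and $\Delta(a\om,a\om')\le\Delta(\om,\om')/10$.

\subsection{The invariant measure}

By Proposition \ref{prop:renewal}, the numbers $Q[w]=c_w\int\psi\circ w^{-1}d\nu^+/\int\psi\,d\nu^+$ define a probability measure $Q$ on $\Sigma^+$. Iterating the renewal identity shows that $x(\cdot)$ pushes $Q|_{[w]}$ to $c_w(\psi\circ w^{-1})\nu^+/\int\psi\,d\nu^+$, because the sets $w'\cdot B^+$ shrink as $|w'|\to\infty$. By \eqref{eq:conf}, the branch $\om\mapsto a\om$ therefore has Jacobian $c_ae^{-\delta\sigma_a(\om)}$ for $Q$.

The logarithms of these Jacobians are uniformly H\"older, so $(T,Q)$ is a Gibbs--Markov map with full branches. For such a map, the densities $dT^n_*Q/dQ=\sum_{|h|=n}c_he^{-\delta\sigma_h}$ converge uniformly to a positive function $H$, and $\PP=HQ$ is invariant and ergodic \cite[\S1]{AD}. By Lemma \ref{lem:cross}(b), $\log H$ is $\Delta$-Lipschitz.

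Given $T^n\om$, the first $n$ letters of $\om$ form the word $h$ with $\PP$-probability $p_h(T^n\om)$, where
\[
p_h(\om)=c_he^{-\delta\sigma_h(\om)}H(h\om)/H(\om).
\]
Uniformly in $h$, we have
\begin{equation}\label{eq:p}
|\log p_h(\om)-\log p_h(\om')|\le C\Delta(\om,\om'),\qquad p_h\asymp\PP[h]\asymp c_he^{-\delta\tau(h)}.
\end{equation}
The moment bound of Proposition \ref{prop:renewal} and Jensen's inequality give
\begin{equation}\label{eq:moment}
\sum_{|h|=n}p_he^{t\sigma_h}\le e^{Cnt}\qquad(0\le t\le2\ep_0).
\end{equation}

Extend $\PP$ to $\Sigma$. Let $Y$ be the suspension of $(\Sigma,T)$ under $r$. Its invariant probability measure is $d\PP\,du/\bar r$, where $\bar r=\int r\,d\PP$.

\begin{proposition}\label{prop:factor}
The map $(\om,u)\mapsto[y(\om),x(\om),u]$ makes $(X,m,\phi^t)$ a factor of $Y$.
\end{proposition}

\begin{proof}
The map commutes with the flows because $[y(\om),x(\om),r(\om)]=\om_1[y(T\om),x(T\om),0]$. Let $m'$ be the image measure, which is ergodic. For $y,y'\in D^-$ and $r_n(\om)\le t<r_{n+1}(\om)$, applying $(\om_1\cdots\om_n)^{-1}$ shows that, in $X$,
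\begin{equation}\label{eq:stable}
\operatorname{dist}\big([y,x(\om),t],[y',x(\om),t]\big)\le Ce^{Cr(T^n\om)}10^{-n}.
\end{equation}
Almost surely $r(T^n\om)=o(n)$. So for almost every $\om$ and every $y\in D^-$, the forward orbit of $[y,x(\om),0]$ equidistributes to $m'$. The law of $x(\om)$ is equivalent to $\psi\nu^+$. By \eqref{eq:conf}, the points that are generic for $m'$ then have positive $m$-measure. As $m$ is ergodic, $m'=m$.
\end{proof}

\subsection{A spectral estimate}

For $s\in\mathbb C$ with $|\Re s|\le\ep_0$, put $b=\operatorname{Im}s$ and
\[
\cL_sf(\om)=\sum_{a\in\cA}p_a(\om)e^{-s\sigma_a(\om)}f(a\om).
\]
Let $A=8C_0$. For a word $w$ and $b\ne0$, define
\[
\|f\|_w=\max\Big\{\sup_{[w]}|f|,\ \frac{\Lip_\Delta(f|_{[w]})}{A|b|}\Big\}.
\]
This quantity does not increase when $w$ is extended.

\begin{lemma}\label{lem:dolg}
There are $N\in\mathbb N$ and $c\in(0,1]$ such that, if $|\Re s|$ is small, $|b|$ is large and $n=\lceil\log|b|\rceil$, then
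\[
\|\cL_s^{nN}f\|_{L^2(\PP)}\le C|b|^{-c}\|f\|_\varnothing.
\]
\end{lemma}

\begin{proof}
Let $K\ge1$ be a large constant, to be chosen in Step 4. Let $K_0$ bound the sum of $\tau$ over the letters of any word in $\cU$. Let $N\ge l$ be the least integer with
\[
10^{-N}A\le\kappa_0/16,\qquad10^{-N}<e^{-C_0(K+K_0)}.
\]
Thus $N=O(K)$. A word $w$ is a \emph{window} if $C_0|b|D(w)\le1$ and no proper prefix of $w$ has this property. A window is \emph{good} if its last letter has $\tau\le K$. By Lemma \ref{lem:cross}(a), a good window satisfies $C_0|b|D(w)>e^{-C_0K}$.

\emph{Step 1: one block.} Put $\vartheta=(1+C/|b|)e^{CN|\Re s|}$. We claim that for each window $w$ and each $\om\in[w]$,
\begin{equation}\label{eq:block}
\|\cL_s^Nf\|_w^2\le\vartheta\sum_{|h|=N}p_h(\om)\|f\|_{hw}^2.
\end{equation}
We also claim that if $w$ is good, there is $u\in\cU$, depending on $w$ and $f$, such that $\|\cL_s^Nf\|_{wu}^2$ is at most $1-\ep_2$ times the right side. Here $\ep_2>0$ depends only on $K$.

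Put $q_h=p_he^{-\Re s\,\sigma_h}$, $\bar q_h=\sup_{[w]}q_h$ and $M_h=\|f\|_{hw}$. On $[w]$ we have $\bar q_h\le(1+C/|b|)q_h$, by \eqref{eq:p} and Lemma \ref{lem:cross}(b). Clearly $|\cL_s^Nf|\le\sum\bar q_hM_h$ on $[w]$. The $\Delta$-Lipschitz constant of $\cL_s^Nf$ on $[w]$ is at most
\begin{equation}\label{eq:half}
\big(C+C_0|b|+10^{-N}A|b|\big)\sum\bar q_hM_h\le\tfrac12A|b|\sum\bar q_hM_h.
\end{equation}
The Cauchy--Schwarz inequality and \eqref{eq:moment} now give \eqref{eq:block}.

Suppose that $w$ is good, and put $t=|b|D(w)$, so that $e^{-C_0K}<C_0t\le1$. Take $u_1,\dots,u_4$ from Lemma \ref{lem:cross}(c). With a fixed letter $a_0$, put $h=a_0^{N-l}u_3$ and $h'=a_0^{N-l}u_4$. Let $z(\om)$ and $z'(\om)$ be the terms of $\cL_s^Nf(\om)$ indexed by $h$ and $h'$. We show that there are $u\in\{u_1,u_2\}$, $h_*\in\{h,h'\}$ and $\ep_1=\ep_1(K)\in(0,\frac14]$ such that
\begin{equation}\label{eq:cancel}
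|z+z'|\le\bar q_hM_h+\bar q_{h'}M_{h'}-\ep_1\bar q_{h_*}M_{h_*}\quad\text{on }[wu].
\end{equation}
The oscillation of $f$ on $[hw]$ is at most $10^{-N}AtM_h\le\kappa_0tM_h/16$, and likewise for $h'$. If $|f|\le M_h/2$ somewhere on $[hw]$, then $|f|\le3M_h/4$ on all of $[hw]$, and \eqref{eq:cancel} holds. The same applies to $h'$.

In the remaining case, $\arg f$ varies by at most $\kappa_0t/4$ on each of $[hw]$ and $[h'w]$. Let $\Theta=\arg(z/z')$. By Lemma \ref{lem:cross}(b) and (c), for $\om\in[wu_1]$ and $\om'\in[wu_2]$ the difference $\Theta(\om)-\Theta(\om')$ is congruent modulo $2\pi$ to a number whose absolute value lies in $[\kappa_0t/2,\pi]$. So on one of these two cylinders, $\Theta$ stays at distance at least $\kappa_0t/4$ from $2\pi\mathbb Z$. On that cylinder,
\[
|z+z'|\le|z|+|z'|-\tfrac1{10}(\kappa_0t/4)^2\min\{|z|,|z'|\}.
\]
Since $|z|\ge\bar q_hM_h/4$ and $|z'|\ge\bar q_{h'}M_{h'}/4$, we get \eqref{eq:cancel} again.

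By \eqref{eq:half} and \eqref{eq:cancel}, $\|\cL_s^Nf\|_{wu}\le\sum\bar q_hM_h-\ep_1\bar q_{h_*}M_{h_*}$. The word $h_*$ lies in a finite set depending only on $N$, so $p_{h_*}$ is bounded below. The Cauchy--Schwarz inequality gives the second claim.

\emph{Step 2: iteration.} Put $f_j=\cL_s^{jN}f$. For $\om\in\Sigma^+$, let $w_j=\om_{jN+1}\cdots\om_{k_j}$ be the window that is a prefix of $T^{jN}\om$. By Lemma \ref{lem:cross}(a), the $k_j$ are nondecreasing, and $k_n\le2nN$ for large $|b|$. Put $w_j^+=\om_{jN+1}\cdots\om_{k_{j+1}}$. Let $G_j$ be the event that $w_j$ is good and is followed in $\om$ by the word $u$ that Step 1 assigns to $w_j$ and $f_{j-1}$. On $G_j$,
\[
C_0|b|D(w_j^+)\le10^{-N}<e^{-C_0(K+K_0)}<C_0|b|D(w_ju).
\]
Hence $w_j^+$ extends $w_ju$, and $k_{j+1}\ge k_j+l$.

Let $F_j=\|f_j\|_{w_j^+}^2$. The word $w_{j-1}^+$ consists of $N$ letters followed by $w_j$. So Step 1 says that
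\[
F_j\le\vartheta(1-\ep_2\mathbf 1_{G_j})\,\EE[F_{j-1}\mid T^{jN}\om].
\]
The events $G_j,G_{j+1},\dots$ depend only on $T^{jN}\om$. Applying the inequality for $j=n,\dots,1$ gives
\begin{equation}\label{eq:iter}
\int|f_n|^2d\PP\le\EE F_n\le\vartheta^n\|f\|_\varnothing^2\ \EE\prod_{j=1}^n(1-\ep_2\mathbf 1_{G_j}).
\end{equation}

\emph{Step 3: using the good windows.} Each $k_j$ is a stopping time for the letters $\om_1,\om_2,\dots$. Let $\mathcal G_j$ be the corresponding $\sigma$-algebra. We have $G_j\in\mathcal G_{j+1}$, since $k_{j+1}\ge k_j+l$ on $G_j$. By \eqref{eq:p} there is $p_0>0$ such that $\PP[w'u]\ge p_0\PP[w']$ for all words $w'$ and all $u\in\cU$. So $\PP(G_j\mid\mathcal G_j)\ge p_0$ whenever $w_j$ is good.

Let $I$ be the number of $j\in[1,n]$ for which $w_j$ is not good. Successive conditioning shows that $(1-\ep_2p_0)^{-(n-I)}\prod_j(1-\ep_2\mathbf 1_{G_j})$ has expectation at most $1$. The last factor of \eqref{eq:iter} is therefore at most
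\[
(1-\ep_2p_0)^{n/2}+\PP(I>n/2).
\]

\emph{Step 4: most windows are good.} Suppose that $j<j'$ and $k_j=k_{j'}=k$. By Lemma \ref{lem:cross}(a),
\[
1<C_0|b|D(\om_{jN+1}\cdots\om_{k-1})\le10^{-(j'-j)N}e^{C_0\tau(\om_k)}.
\]
So at most $2C_0\tau(\om_k)$ of the windows end at position $k$. Hence
\[
I\le2C_0\sum_{k\le2nN}\tau(\om_k)\mathbf 1_{\tau(\om_k)>K}.
\]
Put $\beta=\ep_0/2C_0$. Conditioning each letter on the later ones and using \eqref{eq:moment}, we find $\EE e^{\beta I}\le(1+Ce^{-\ep_0K})^{2nN}$. Since $N=O(K)$, we can fix $K$ so that this is at most $e^{\beta n/4}$. Then $\PP(I>n/2)\le e^{-\beta n/4}$.

The last factor of \eqref{eq:iter} is thus at most $2e^{-cn}$. Finally $\vartheta\le e^{c/2}$ when $|\Re s|$ is small and $|b|$ is large.
\end{proof}

Fix $\theta\in[\frac1{10},1)$. Let $\cH$ be the space of functions on $\Sigma^+$ for which $|f|_\theta=\sup|f(\om)-f(\om')|\theta^{-|\om\wedge\om'|}$ is finite, with norm $\|f\|_\infty+|f|_\theta$. By \eqref{eq:p} and \eqref{eq:moment}, $\cL_s$ is an analytic family of operators on $\cH$ for $|\Re s|<\ep_0$.

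\begin{proposition}\label{prop:resolvent}
For some $\ep>0$, the operator $(1-\cL_s)^{-1}$ on $\cH$ is meromorphic for $|\Re s|<\ep$, and its norm is $O(b^2)$ for large $|b|$. Its only pole is a simple one at $s=0$, with residue $f\mapsto\bar r^{-1}\int f\,d\PP$.
\end{proposition}

\begin{proof}
Put $\lambda=e^{C|\Re s|}$. From \eqref{eq:p}, \eqref{eq:moment} and Lemma \ref{lem:cross}(b) we get $\|\cL_s^k\|_\infty\le\lambda^k$ and
\begin{align}
|\cL_s^kf|_\theta&\le\lambda^k\big(C(1+|b|)\|f\|_\infty+\theta^k|f|_\theta\big),\label{eq:ly}\\
\|\cL_s^kf\|_\infty&\le C\lambda^k\big(\|f\|_{L^2}+\theta^k|f|_\theta\big).\label{eq:sup}
\end{align}
For \eqref{eq:sup}, use the Cauchy--Schwarz inequality and compare $f(h\om)$ with the values of $f$ on $[h]$. In the norm $\|f\|_{(b)}=\|f\|_\infty+|f|_\theta/(1+|b|)$, it follows that $\|\cL_s^k\|_{(b)}\le C\lambda^k$.

Let $|b|$ be large and $\|f\|_{(b)}\le1$. Let $k$ be the least integer with $\theta^k\le(1+|b|)^{-2}$. There is a function $f^*$, bounded by $1$ and constant on cylinders of length $k$, with $\|f-f^*\|_\infty\le1/|b|$. It satisfies $\|\cL_s^kf^*\|_\varnothing\le C\lambda^k$. Lemma \ref{lem:dolg} then gives $\|\cL_s^{k+nN}f\|_{L^2}\le C\lambda^{k+nN}|b|^{-c}$. Applying \eqref{eq:sup} and then \eqref{eq:ly}, we obtain
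\[
\|\cL_s^{3k+nN}\|_{(b)}\le C\lambda^{3k+nN}|b|^{-c}.
\]
Since $3k+nN=O(\log|b|)$, this is at most $\frac12$ for small $|\Re s|$ and large $|b|$. Summing the Neumann series gives $\|(1-\cL_s)^{-1}\|_{(b)}\le C|b|$, and hence the bound on $\cH$.

Now let $s=ib$ with $b$ arbitrary. The unit ball of $\cH$ is compact in $L^2(\PP)$, and $\cL_{ib}$ does not increase $L^2$ norms. By \eqref{eq:ly}, \eqref{eq:sup} and Hennion's theorem \cite{He}, its essential spectral radius on $\cH$ is less than $1$.

Suppose that $\cL_{ib}f=f\ne0$. Then $|f|\le\cL_0|f|$, so $|f|$ is constant by ergodicity. Equality in the triangle inequality gives $e^{-ib\sigma_a(\om)}f(a\om)=f(\om)$ for all $a$ and $\om$. So $f^j$ is fixed by $\cL_{ijb}$ for every $j\ge1$. By the previous paragraph $b=0$, and then $f$ is constant. As $\cL_0$ is power bounded, $1$ is a simple eigenvalue of $\cL_0$. It perturbs to an eigenvalue $1-\bar rs+O(s^2)$ of $\cL_s$. The proposition follows by compactness in the bounded range of $b$.
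\end{proof}

\section{Mixing}\label{sec:mix}

\subsection{Exponential mixing}

We regard functions on $X$ as functions on $Y$, by Proposition \ref{prop:factor}. Integrals are taken with respect to the invariant probability measure, and $\|\cdot\|_\alpha$ is the $\alpha$-H\"older norm on $X$. Decreasing $\alpha$ only strengthens the statements below, so we assume that $\alpha$ is small compared with $\ep_0$. We put $\theta=10^{-\alpha}$. A \emph{future function} is a bounded measurable function of $(\om,u)$, $0\le u<r(\om)$, that depends only on $u$ and on $\om_1,\om_2,\dots$.

\begin{lemma}\label{lem:future}
Let $f$ be $\alpha$-H\"older on $X$ and let $t\ge0$.
\begin{enumerate}[(a)]
\item There is a future function $f^{(t)}$ with $\|f^{(t)}\|_\infty\le\|f\|_\infty$ and $\|f\circ\phi^t-f^{(t)}\|_{L^1}\le Ce^{-ct}\|f\|_\alpha$.
\item Every future function $G$ satisfies $\big|\int f\cdot G\circ\phi^t-\int f\int G\big|\le Ce^{-ct}\|f\|_\alpha\|G\|_\infty$.
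\end{enumerate}
\end{lemma}

\begin{proof}
(a) Put $f^{(t)}(\om,u)=f([e^-,x(\om),u+t])$, and define $n$ by $r_n(\om)\le u+t<r_{n+1}(\om)$. By \eqref{eq:stable}, the difference is at most $C\|f\|_\alpha e^{C\alpha r(T^n\om)}\theta^n$. The factor $e^{C\alpha r(T^n\om)}$ is a fixed $L^2$ function on $Y$ composed with $\phi^t$. By \eqref{eq:moment}, $\PP(r_k>t)\le e^{C\ep_0k-\ep_0t}$. So for small $c'>0$, the set where $n<c't$ has exponentially small measure. The Cauchy--Schwarz inequality concludes.

(b) We may assume that $\int G=0$ and $\|f\|_\alpha=\|G\|_\infty=1$. Mollify $f$ along the flow at a scale $\varrho\in(0,1)$. This changes $f$ by $O(\varrho^\alpha)$. The new function, still called $f$, has five derivatives along the flow, all with H\"older norm $O(\varrho^{-5})$.

Let $\zeta$ be a smooth nondecreasing function equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. Put $\chi(\om,u)=\zeta(u)-\zeta(u-r(\om))$. The translates of $\chi$ under $(\om,u)\mapsto(T\om,u-r(\om))$ sum to $1$. For $\om\in\Sigma^+$, let $F(\om,u)$ be the conditional expectation of $\chi f$ given the future $\om$. Put $G(\om,t)=G(\phi^t(\om,0))$ for $t\ge0$, and $G(\om,t)=0$ for $t<0$. The function
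\[
\Psi(t)=\iint F(\om,u)\,G(\om,t+u)\,du\,d\PP
\]
is continuous and bounded. It equals $\bar r\int f\cdot G\circ\phi^t$ for $t\ge0$, and it is $O(e^{\ep_0t})$ as $t\to-\infty$. Put $\widehat F_s=\int e^{su}F(\cdot,u)\,du$ and $\widehat G_s=\int_0^re^{-su}G(\cdot,u)\,du$. For small $\Re s>0$,
\begin{align}
\int_\R e^{-st}\Psi(t)\,dt&=\sum_{n\ge0}\int\widehat F_s\,e^{-sr_n}\,\widehat G_s\circ T^n\,d\PP\notag\\
&=\int\widehat F_s\widehat G_s\,d\PP+\int\big((1-\cL_s)^{-1}\cL_s\widehat F_s\big)\,\widehat G_s\,d\PP.\label{eq:laplace}
\end{align}

By \eqref{eq:p}, the conditional laws of the past given two futures $\om,\om'$ differ by a density $1+O(\Delta(\om,\om'))$. Also $\phi^u$ is $Ce^{Cu}$-Lipschitz for $u\ge0$. So for $j\le5$, the function $\om\mapsto\bd_u^jF(a\om,u)$ has $\cH$-norm $O(\varrho^{-5}e^{C\alpha\tau(a)})$, and it vanishes unless $0\le u\le\tau(a)+2$. Integrating by parts five times and using \eqref{eq:moment}, we find for small $|\Re s|$ that
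\[
\|\widehat F_s\|_{L^2}+\|\cL_s\widehat F_s\|_\cH\le C\varrho^{-5}(1+|b|)^{-4},\qquad\|\widehat G_s\|_{L^2}\le C.
\]
By Proposition \ref{prop:resolvent}, \eqref{eq:laplace} extends analytically to a strip $|\Re s|\le\ep'$, where it is $O(\varrho^{-5}(1+|b|)^{-2})$. There is no pole at $0$ because $\int\widehat G_0\,d\PP=0$. Moving the line of Laplace inversion to $\Re s=-\ep'$ gives $|\Psi(t)|\le C\varrho^{-5}e^{-\ep't}$. Take $\varrho=e^{-\ep't/6}$.
\end{proof}

\begin{theorem}\label{thm:mix}
For every $\alpha\in(0,1]$ there is $c>0$ such that, for all $k\ge1$, all $\alpha$-H\"older functions $f_0,\dots,f_k$ on $X$ and all $t_0<\dots<t_k$,
\[
\Big|\int\prod_{i=0}^kf_i\circ\phi^{t_i}\,dm-\prod_{i=0}^k\int f_i\,dm\Big|\le C_{\alpha,k}\,e^{-c\min_i(t_{i+1}-t_i)}\prod_{i=0}^k\|f_i\|_\alpha.
\]
The same holds for H\"older functions on $SM$.
\end{theorem}

\begin{proof}
We may assume that $t_0=0$ and $\|f_i\|_\alpha=1$. Put $t=t_1/2$ and $G=\prod_{i\ge1}f_i^{(t_i-t)}$. By Lemma \ref{lem:future}(a), $G\circ\phi^t$ is within $Cke^{-ct}$ of $\prod_{i\ge1}f_i\circ\phi^{t_i}$ in $L^1$. By part (b), the integral in the statement is then within $Cke^{-ct}$ of $\int f_0\int\prod_{i\ge1}f_i\circ\phi^{t_i}$. Now use induction on $k$. The last claim holds because the map $X\to SM$ is Lipschitz.
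\end{proof}

\subsection{The topological mixing time}

\begin{theorem}\label{thm:top}
Suppose that $M$ is closed. There is $C>0$ such that any two balls $U,U'\subset SM$ of radius $\rho\le1/2$ satisfy $\phi^tU\cap U'\ne\varnothing$ for all $t\ge C\log(1/\rho)$. This fails if $C\log(1/\rho)$ is replaced by any function that is $o(\log(1/\rho))$.
\end{theorem}

\begin{proof}
We first show that every spherical ball of radius $\rho$ in $\bd\Om$ has $\nu_o$-measure at least $c\rho^C$. Let $O$ be a neighborhood of the base point of $e^+$ over which all flags of $\Lam$ lie in $B^+$. By Theorem \ref{thm:blayac}(d) and Corollary \ref{cor:span}, finitely many translates of $O$ cover $\bd\Om$. So it suffices to treat small balls $B(\xi,\rho)\subset O$.

The ball $B(\xi,\rho/2)$ has surface measure at least $c\rho^{d-1}$. Apply \eqref{eq:ld} to surface measure, with $t=C_1\log(1/\rho)$ and $C_1$ large. We find a flag $x$ over $B(\xi,\rho/2)$ such that $[e^-,x,0]$ has more than $\kappa t$ crossings during $[0,t]$. Let $\gam$ be the last element crossed. It is a product of at least $\kappa t-1$ contractions, and $\tau(\gam)\le t+1$. The set $\gam\cdot B^+$ contains $x$ and has diameter $O(10^{-\kappa t})$, so it lies over $B(\xi,\rho)$. By \eqref{eq:conf}, its $\nu_o$-measure is at least $ce^{-\delta t}=c\rho^{\delta C_1}$. This proves the claim.

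Now consider a ball of radius $\rho$ in $SM$, and lift its center to a fixed compact subset of $S\Om$. Any line whose endpoints are within $c\rho$ of those of the center spends time at least $c\rho$ in the ball. By Theorem \ref{thm:blayac}(b), the ball has $m$-measure at least $c\rho^C$.

Take Lipschitz functions $0\le f,f'\le1$ that vanish outside $U$ and $U'$, equal $1$ on the concentric balls of radius $\rho/2$, and have Lipschitz norm $O(1/\rho)$. Theorem \ref{thm:mix} gives
\[
\int f\cdot f'\circ\phi^t\,dm\ge c\rho^C-C\rho^{-2}e^{-ct}.
\]
This is positive once $t$ exceeds a large multiple of $\log(1/\rho)$.

Conversely, the flow on $SM$ is Lipschitz because $\bd\Om$ is. So $\phi^tU$ has diameter at most $Ce^{Ct}\rho$, and it cannot meet every ball of radius $\rho$ when $t=o(\log(1/\rho))$.
\end{proof}

\section{Applications to counting}\label{sec:count}

\begin{theorem}\label{thm:count}
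The number $\pi(t)$ of oriented primitive rank one closed geodesics of length at most $t$ satisfies $\pi(t)=\Li(e^{\delta t})+O(e^{(\delta-c)t})$ for some $c>0$.
\end{theorem}

\begin{proof}
First, every Lipschitz function $K$ on $X\times X$ satisfies
\begin{equation}\label{eq:kernel}
\int K(v,\phi^tv)\,dm=\iint K\,dm\,dm+O(e^{-ct}\|K\|_{\Lip}).
\end{equation}
To see this, take a partition of unity $(f_i)$ subordinate to balls $B(v_i,\rho)$, whose cardinality and Lipschitz norms are $O(\rho^{-C})$. Replace $K(v,v')$ by $\sum f_i(v)K(v_i,v')$, apply Theorem \ref{thm:mix}, and let $\rho$ be a small power of $e^{-t}$.

Call $\gam$ \emph{axial} if it is proximal on $W$ and its repelling and attracting points $\gam^-,\gam^+$ are the flags of an orbit in $\tX$, its \emph{axis}. The top eigenvalue of $\gam$ is then $e^{2\ell(\gam)}$. Rank one elements are axial, by Lemma \ref{lem:limit} applied to their powers. Let $\chi$ be a compactly supported Lipschitz function on $\tX$. We claim that for all Lipschitz functions $\zeta$ supported in $[-2,2]$,
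\begin{equation}\label{eq:trace}
\sum_{\gam\text{ axial}}e^{-\delta\ell(\gam)}\zeta(t-\ell(\gam))\int_{\operatorname{axis}\gam}\chi=\widetilde m(\chi)\int\zeta+O(e^{-ct}\|\zeta\|_{\Lip}).
\end{equation}

We may assume that $\chi$ is supported in the interior of a chart $[D^-,D^+,\R]$ as in Section \ref{sec:coord}, centered at an arbitrary point of $\tX$. Crossings still refer to the section $\cS$. Put $\Phi(y,x)=\int\chi([y,x,u])\,du$. Fix compactly supported Lipschitz functions $g^\pm\ge0$ on the interior of $D^\pm$ and $g^0\ge0$ on $\R$, with integral $1$ for $\nu^\pm$ and for Lebesgue measure. For $v=[y,x,u]$ and $v'=[y',x',u']$, put $j=\frac12\log(\ip{x'}{y'}/\ip x{y'})$ and
\[
\widetilde K(v,v')=g^-(y)g^+(x')g^0(u)\,\Phi(y',x)\,\zeta(u'-u+j)\,\ip yx^{\delta/2}e^{\delta j}.
\]
By \eqref{eq:conf}, $\iint\widetilde K\,d\widetilde m\,d\widetilde m=\widetilde m(\chi)\int\zeta$. Applying \eqref{eq:kernel} to the sum of the $\Gam\times\Gam$-translates of $\widetilde K$, we see that the right side of \eqref{eq:trace} equals $\sum_\gam I_\gam$, where
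\begin{align*}
I_\gam&=\int\widetilde K(v,\gam^{-1}\phi^tv)\,d\widetilde m(v)\\
&=\iint g^-(y)g^+(x')\,\Phi(y',x)\,\zeta(t-\sigma+j)\,e^{-\delta(\sigma-j)}\,d\nu^-(y)\,d\nu^+(x').
\end{align*}
In the last line $x=\gam\cdot x'$, $y'=\gam^{-1}\cdot y$ and $\sigma=\sigma(\gam,x')$.

We compare $I_\gam$ with the term of $\gam$ in \eqref{eq:trace}. If either is nonzero, there are points $v=[y,x,u]$ and $v'=[y',x',u']=\gam^{-1}\phi^tv$ in a fixed compact subset $Z$ of the chart, with $(y',x)$ in the support of $\Phi$. Both quantities are $O(e^{-\delta t}\|\zeta\|_\infty)$. So by Proposition \ref{prop:ld}, the elements of $\cB_t$ contribute $O(e^{-ct}\|\zeta\|_\infty)$ to each sum.

Let $\gam\notin\cB_t$. The orbit of $v$ crosses elements $g_1,\dots,g_k$ at times $t_1<\dots<t_k$ in $[0,t]$, with $k>\kappa t$. By \eqref{eq:norm},
\[
\|\gam\|_W\asymp e^{2t},\qquad\|g_1\|_W\asymp e^{2t_1},\qquad\|g_k^{-1}\gam\|_W\asymp e^{2(t-t_k)}.
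\]
Applying \eqref{eq:gap} to $g_1^{-1}g_k$ gives $\|\wedge^2\gam\|_W\le Ce^{4t}\varrho$, where $\varrho=10^{-\kappa t}$. Thus $e^{-2t}\gam$ is within $O(\varrho)$ of an operator of rank one. It maps $x'$ to a multiple of $x$, and its adjoint maps $y$ to a multiple of $y'$, with both factors comparable to $1$. Hence $e^{-2t}\gam=\lambda\ip\cdot{y'}x+O(\varrho)$ with $\lambda\asymp1$. Since $\ip x{y'}\ge\frac12$, for large $t$ the element $\gam$ is axial, with $\gam^\pm\in D^\pm$ and
\[
e^{-2\ell(\gam)}\gam=\frac{\ip\cdot{\gam^-}\gam^+}{\ip{\gam^+}{\gam^-}}+O(\varrho).
\]
Consequently $x=\gam^++O(\varrho)$, $y'=\gam^-+O(\varrho)$ and $\sigma-j=\ell(\gam)+O(\varrho)$ throughout the integral defining $I_\gam$. So
\[
I_\gam=e^{-\delta\ell(\gam)}\zeta(t-\ell(\gam))\Phi(\gam^-,\gam^+)+O(\varrho e^{-\delta t}\|\zeta\|_{\Lip}).
\]
By the definition of $\delta$, there are at most $e^{(\delta+o(1))t}$ such elements. This proves \eqref{eq:trace}.

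Choose $\chi\ge0$ with $\sum_\gam\chi\circ\gam=1$, so that $\widetilde m(\chi)=1$. Let $\Theta(t)$ be the sum of $\int_{\operatorname{axis}\gam}\chi$ over axial $\gam$ with $\ell(\gam)\le t$. Approximate $e^{-\delta u}\mathbf 1_{[0,1)}(u)$ from above and below by functions $\zeta$ with Lipschitz norm $O(e^{ct/2})$. Then \eqref{eq:trace} gives
\[
\Theta(t)-\Theta(t-1)=e^{\delta t}\Big(\int_0^1e^{-\delta u}du+O(e^{-ct/2})\Big).
\]
Summing, $\Theta(t)=e^{\delta t}/\delta+O(e^{(\delta-c)t})$ for a smaller $c$.

The centralizer of an axial element is the cyclic stabilizer of its axis. So each axial conjugacy class contributes to $\Theta$ the primitive period of its closed orbit. By Theorem \ref{thm:blayac}(c), the classes that do not have rank one contribute $O(te^{\delta't})$. Proper powers contribute $O(t\Theta(t/2))$. Hence $\int_0^tu\,d\pi(u)=e^{\delta t}/\delta+O(e^{(\delta-c)t})$, and partial summation finishes the proof.
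\end{proof}

\end{document}
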